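\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{tikz-cd}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\colim}{colim}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\one}{\mathbf{1}}
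\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\id}{\mathrm{id}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\begin{document}
\title[Positive loops on universally tight three-manifolds]{Positive loops of contactomorphisms on universally tight three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed universally tight contact three-manifold whose fundamental group is not virtually free has no positive loop of contactomorphisms unless it is Seifert fibered.
The loops are not assumed to be contractible, and no filling or special contact form is needed.
In the Seifert case, the orbits of any positive loop have infinite order in the fundamental group.
The proof quantizes a cut-off of the lifted loop by microlocal sheaves and compares it with the coarse fundamental class of the universal cover.
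It also applies in every dimension to manifolds covered by the standard contact Euclidean space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
Positivity of contact isotopies is a basic source of rigidity in contact topology.
An isotopy of a cooriented contact manifold $Y$ is \emph{positive} if its contact Hamiltonian is positive.
For closed $Y$, Eliashberg and Polterovich \cite{EP2000} showed that non-negative isotopies define a bi-invariant partial order on the group $\Cont_0(Y)$ exactly when there is no positive loop, and on its universal cover exactly when there is no contractible one.
These two conditions have since been related to contact squeezing, Reeb dynamics and norms on contactomorphism groups, for instance in \cite{AFM2015,EKP2006,FPR2018,HS2024,Shelukhin2026}. A survey is given in \cite{Uljarevic2025}.

The absence of all positive loops is the stronger condition, and any periodic Reeb flow violates it.
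It is known for large classes of cosphere bundles \cite{CN2010,FLS2015,GKS2012}.
The result closest to ours is due to Albers, Fuchs and Merry \cite[Theorem~1.5]{AFM2015}: if $Y$ is \emph{hypertight}, that is, some contact form has no contractible Reeb orbit, then the orbits of a positive loop have infinite order in $\pi_1(Y)$.
By Hofer's work \cite{Hofer1993}, a hypertight three-manifold is universally tight and has trivial $\pi_2$.
To our knowledge the converse is open even for aspherical manifolds; see \cite{CH2005} for constructions of hypertight forms.
On the other hand, positive loops do exist on some overtwisted three-manifolds \cite{CP2016,Hedicke2026}.
We show here that universal tightness can replace the dynamical hypothesis, and that connected sums can be allowed.

The first difficulty is that a universally tight manifold comes with neither a filling nor a convenient Reeb flow.
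We therefore work on the universal cover, whose compact subsets embed in the standard $\RR^3$ and hence in a cosphere bundle.
A cut-off of the lifted loop is a non-negative isotopy of that cosphere bundle, and it has a sheaf quantization and a continuation morphism by the theorem of Guillermou, Kashiwara and Schapira \cite{GKS2012}.

The second difficulty is that the loop need not be contractible, so there is no homotopy to cut off.
We use only that its endpoint is the identity on a large region, and so commutes with every isotopy supported there.
The continuation morphism vanishes near any point that moves positively, and conjugation spreads this vanishing over a Darboux ball of any size.
Shrinking Darboux balls by conjugation is a familiar device from \cite{EKP2006,FPR2018}.
For connected sums the relevant regions are balls with holes, and we introduce \emph{almost shrinkable} sets to deal with them.

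It remains to turn this vanishing into a contradiction.
We split the cut-off loop into pieces of bounded size and obtain a \v Cech-type resolution of the identity kernel.
It shows that the top cohomology class cannot come from the nerve of a uniformly bounded cover.
This is impossible when the covering space is \emph{large}, a notion which goes back to Gromov \cite{Gromov1983} and which we use in the coarse homological form of \cite{GY2000,Roe1993}.
The outcome is the following statement, valid in every dimension $m\ge3$.

\begin{bigtheorem}[Theorem~\ref{thm:main}]
Let $Y$ be a closed connected contact manifold, and let $\hat Y\to Y$ be a large covering with an almost shrinkable exhaustion. Then no positive loop of contactomorphisms of $Y$ lifts to a loop on $\hat Y$.
\end{bigtheorem}

In dimension three the hypotheses follow from Eliashberg's classification theorems.
Recall that the fundamental group of a closed three-manifold fails to be virtually free exactly when some prime summand is aspherical.

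\begin{bigtheorem}[Theorem~\ref{thm:three}]\label{big:three}
Let $Y$ be a closed connected universally tight contact three-manifold whose fundamental group is not virtually free. If $Y$ admits a positive loop of contactomorphisms, then its orbits have infinite order in $\pi_1(Y)$, and $Y$ is Seifert fibered.
\end{bigtheorem}

In particular, a universally tight contact structure on a hyperbolic three-manifold has no positive loop at all.
The same holds on a non-trivial connected sum with an aspherical summand, which is never hypertight.
The exceptions are necessary, since prequantization bundles over surfaces, the standard $S^3$ and the standard $S^1\times S^2$ all carry positive loops \cite{EKP2006,HS2024}.
We do not determine which of the excepted manifolds carry one.

\begin{bigtheorem}[Theorem~\ref{thm:euclidean}]
If the universal cover of a closed connected contact manifold $Y$ is the standard contact $\RR^m$, $m\ge 3$, then the orbits of every positive loop have infinite order in $\pi_1(Y)$.
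\end{bigtheorem}

\subsection*{Summary of the Paper}
Section~\ref{sec:prelim} collects what we need about contact isotopies, kernels and continuation morphisms.

In Section~\ref{sec:vanishing} we prove that the square of the continuation morphism of a loop vanishes on almost shrinkable sets.

Section~\ref{sec:nerve} contains the \v Cech argument, which is a formal statement about cubes of kernels.

The two are combined in Section~\ref{sec:large}, and the hypotheses are verified for our examples in Section~\ref{sec:applications}.

Appendix~\ref{app:families} proves the properties of continuation morphisms that are used throughout.

\section{Preliminaries}\label{sec:prelim}
\subsection{Conventions}
The following will be in force everywhere.
\begin{enumerate}
\item Contact manifolds are cooriented and have dimension $m=2n-1\ge3$. The space $\RR^m$ carries its standard contact structure.
\item A closed contact manifold $Y$ is given a contact form and a Riemannian metric. Coverings $\hat Y$ are connected and carry the lifted form and metric. The closed $r$-neighborhood of $A\subset\hat Y$ is written $A^{+r}$.
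\item We put $M\coloneqq S^n$ and $Z\coloneqq S^*M$, with projection $\pi:Z\to M$. The ray of a non-zero covector $p$ is written $[p]\in Z$.
\item A sheaf is an object of the unbounded derived $\infty$-category of sheaves of real vector spaces, and $\MS$ denotes its microsupport. All functors are derived, and cohomology has real coefficients. The results of \cite{KS1990} quoted below hold in this setting by \cite{RS2018}; see also \cite{GV2024,Kuo2023}.
\end{enumerate}

\subsection{Contact isotopies}
A contact isotopy $a=(a_t)_{t\in[0,1]}$ starts at the identity.
Given a contact form $\alpha$, its Hamiltonian is defined by $h^a_t\circ a_t=\alpha(\partial_ta_t)$, and $\supp a$ is the closure of the union of the supports of the $h_t^a$.
We call $a$ \emph{non-negative} if $h^a\ge0$, and a \emph{loop} if $a_1=\id$.
Products and inverses of isotopies are taken pointwise in $t$. If $a_t^*\alpha=e^{f_t}\alpha$, then
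\begin{align}\label{eq:hamiltonians}
h^{ab}_t&=h_t^a+(e^{f_t}h_t^b)\circ a_t^{-1},&
h^{a^{-1}b}_t&=e^{-f_t}\cdot\big((h_t^b-h_t^a)\circ a_t\big).
\end{align}
Hence a product of non-negative isotopies is non-negative, and $a^{-1}b$ is non-negative whenever $h^a\le h^b$.

\subsection{Kernels and their output sets}
A \emph{kernel} is a sheaf on $M\times M$. The convolution
\[
F*G\coloneqq q_{13!}\big(q_{12}^{-1}F\otimes q_{23}^{-1}G\big)
\]
is associative and preserves colimits in each variable. Its unit is the constant sheaf $\one$ on the diagonal. Since $m>n$, we have
\begin{equation}\label{eq:no top class}
\Hom(\one,\one[m])=H^m(M)=0.
\end{equation}

\begin{definition}[Output set]
For a kernel $G$, let $\Sigma(G)\subset Z$ be the closure of
\[
\{[p]\mid (p,q)\in\MS(G)\subset T^*M\times T^*M,\ p\neq0\}.
\]
For an open set $W\subset Z$, let $\cN_W$ be the category of kernels $G$ with $\Sigma(G)\cap W=\varnothing$.
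\end{definition}

We will use three standard facts.
\begin{enumerate}
\item[(K1)] The category $\cN_W$ is defined by a closed conic condition on the microsupport. It is therefore closed under shifts, limits and colimits, and its inclusion has a left adjoint $L_W$ \cite{Kuo2023}. Thus every kernel lies in a triangle
\[
\Gamma_WG\longrightarrow G\longrightarrow L_WG
\]
with $L_WG\in\cN_W$ and $\Hom(\Gamma_WG,N)=0$ for all $N\in\cN_W$.
\item[(K2)] Let $F$ be a sheaf on any manifold, and let $\varphi$ be a smooth function on an open subset $O$ of the cotangent bundle. If $\varphi$ vanishes on $\MS(F)\cap O$, then this set is a union of integral curves of the Hamiltonian vector field of $\varphi$. This is the involutivity theorem \cite[Proposition~6.5.2 and Theorem~6.5.4]{KS1990}.
\item[(K3)] Identify $Z$ with the unit conormal bundle of the diagonal by $[p]\mapsto(p,-p)$, and put $\mu(G)\coloneqq\mu hom(\one,G)|_Z$. Then $\mu$ is an exact functor from kernels to sheaves on $Z$, and
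\begin{align*}
\mu(\one)&=\RR_Z,&\supp\mu(G)&\subset\Sigma(G).
\end{align*}
See \cite[Proposition~4.4.3 and Corollary~5.4.10]{KS1990}.
\end{enumerate}

\subsection{Continuation morphisms}
\begin{assumption}\label{ass:ball}
We fix an open Darboux ball in $Z$ whose image under $\pi$ lies in a hemisphere. All contact isotopies of $Z$ below are supported in this ball.
\end{assumption}

By \cite{GKS2012}, a contact isotopy $g$ of $Z$ has a kernel $K_g$ whose microsupport, away from the zero section, is the twisted graph of the homogeneous lift of $g_1$.
One has $K_{\id}=\one$ and $K_{gg'}\simeq K_g*K_{g'}$, so $K_g$ is invertible.
A non-negative isotopy $a$ also has a \emph{continuation morphism} $c_a:\one\to K_a$.

\begin{notation}
For a non-negative isotopy $a$, we write $D_a$ for the fiber of $c_a$, so that there is a triangle
\[
D_a\longrightarrow\one\xrightarrow{\ c_a\ }K_a.
\]
\end{notation}

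\begin{proposition}\label{prop:continuation}
Let $a$ and $b$ be non-negative isotopies of $Z$, let $g$ be any contact isotopy of $Z$, and let $G$ be a kernel.
\begin{enumerate}
\item We have $c_{ab}=c_a*c_b$.
\item If every $g_s$ commutes with $a_1$, then the arrows $c_a$ and $K_g*c_a*K_g^{-1}$ are isomorphic.
\item We have $\Sigma(K_g*G)=g_1(\Sigma(G))$.
\item We have $\Sigma(D_a*G)\subset\supp a$. If $\Sigma(G)\cap\supp a=\varnothing$, then $D_a*G=0$.
\end{enumerate}
\end{proposition}

Properties of this kind are developed in \cite{GKS2012,Kuo2023}. We recall the definition of $c_a$ and prove the statements in the form we need in Appendix~\ref{app:families}.

\section{Almost shrinkable sets and the vanishing theorem}\label{sec:vanishing}
We now consider a non-negative isotopy which is a positive loop on part of $Z$, and show that its continuation morphism is nilpotent there.
The exponent is $2$, regardless of the size of that part.

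\begin{definition}[Almost shrinkable sets]
An open contact manifold $U$ is \emph{shrinkable} if each compact subset of $U$ can be moved into any given non-empty open subset by a compactly supported contact isotopy of $U$.

An open contact manifold $\Omega$ is \emph{almost shrinkable} if it has a closed subset $T$, possibly empty, such that $T$ is a contact submanifold of positive codimension and $\Omega\setminus T$ is shrinkable.
\end{definition}

\begin{example}\label{ex:balls}
The space $\RR^m$ and its open round balls about the origin are shrinkable. Indeed, a cut-off of the dilations $(x,y,z)\mapsto(\lambda x,\lambda y,\lambda^2z)$, $\lambda\le1$, moves a compact set as close to the origin as we like, and compactly supported contact isotopies act transitively on points.
\end{example}

\begin{theorem}[Vanishing theorem]\label{thm:vanishing}
Let $\Omega\subset Z$ be an almost shrinkable open set. Let $\psi$ be a non-negative isotopy of $Z$ such that $h^\psi_t>0$ on $\Omega$ for all $t$, and $\psi_1=\id$ on $\Omega$. Then
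\[
c_\psi*c_\psi:\one\longrightarrow K_\psi*K_\psi
\]
factors through an object of $\cN_\Omega$.
\end{theorem}

Until the end of this section we write $K\coloneqq K_\psi$, $c\coloneqq c_\psi$ and $U\coloneqq\Omega\setminus T$.

\begin{definition}
We say that $c$ \emph{vanishes on} an open set $W\subset Z$ if, for every kernel $G$, the morphism $c*G:G\to K*G$ factors through an object of $\cN_W$.
\end{definition}

By (K1), this is the same as asking that the composite $\Gamma_WG\to G\to K*G$ be zero for every $G$.

\subsection{Vanishing on shrinkable sets}
\begin{lemma}\label{lem:point}
Every point $z\in\Omega$ has an open neighborhood on which $c$ vanishes.
\end{lemma}
\begin{proof}
Choose a function $\eta\ge0$ with $\eta(z)>0$ and $\eta\le h_t^\psi$ for all $t$, and let $b$ be the isotopy generated by $\epsilon\eta$, where $0<\epsilon\le1$.
By \eqref{eq:hamiltonians}, the isotopy $b^{-1}\psi$ is non-negative.
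Proposition~\ref{prop:continuation}(1) gives $c=c_b*c_{b^{-1}\psi}$, so $c*G$ factors through $c_b*G$.

The fibers of $\pi$ are Legendrian and $\eta(z)>0$, so the vector field of $\eta$ is not vertical at $z$.
For small $\epsilon$ we therefore have $\pi(b_1^{-1}(z))\neq\pi(z)$.
Take an open neighborhood $O\subset M$ of $\pi(z)$ whose closure misses $\pi(b_1^{-1}(z))$, and put
\[
W\coloneqq\pi^{-1}(O)\setminus b_1\big(\pi^{-1}(\overline O)\big).
\]
This is an open neighborhood of $z$.

Let $G_O\coloneqq G\otimes\RR_{O\times M}$. The cone of $G_O\to G$ is supported over $M\setminus O$, so it lies in $\cN_W$. Hence $\Gamma_WG\to G$ lifts to $G_O$.
The composite $\Gamma_WG\to G\to K_b*G$ then factors through $K_b*G_O$.
Since $\Sigma(G_O)\subset\pi^{-1}(\overline O)$, this kernel lies in $\cN_W$ by Proposition~\ref{prop:continuation}(3). The composite is therefore zero.
\end{proof}

\begin{lemma}\label{lem:spread}
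The morphism $c$ vanishes on every relatively compact open subset $W$ of $U$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:point}, $c$ vanishes on some non-empty open set $W_0\subset U$.
As $U$ is shrinkable, there is a contact isotopy $g$ with compact support in $U$ such that $W\subset g_1(W_0)$.
Since $\psi_1$ is the identity on $U$, it commutes with every $g_s$.
By Proposition~\ref{prop:continuation}(2), the arrow $c*G$ is isomorphic to
\[
K_g*\big(c*(K_g^{-1}*G)\big).
\]
The arrow in the outer parentheses factors through an object of $\cN_{W_0}$. By Proposition~\ref{prop:continuation}(3), convolution with $K_g$ sends $\cN_{W_0}$ into $\cN_{g_1(W_0)}\subset\cN_W$.
\end{proof}

\subsection{Removal of a contact submanifold}
\begin{lemma}\label{lem:removal}
We have $\cN_U=\cN_\Omega$.
\end{lemma}
\begin{proof}
Let $G\in\cN_U$, and let $X$ be the part of $\MS(G)$ in the open set $\{(p,q)\mid p\ne0,\ [p]\in\Omega\}$.
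Then $X$ lies in the submanifold $\{[p]\in T\}$, which is symplectic and has positive codimension.
Near any point of this submanifold there are functions $\varphi_1$ and $\varphi_2$ which vanish on it and have non-zero Poisson bracket.
By (K2), the integral curve of $\varphi_1$ through a point of $X$ stays in $X$. But $\varphi_2$ is not constant along such a curve. Hence $X$ is empty.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:vanishing}}]
Exhaust $U$ by relatively compact open subsets $W_1\subset W_2\subset\cdots$, and put $E_i\coloneqq\Gamma_{W_i}\one$ and $L_i\coloneqq L_{W_i}\one$.
The categories $\cN_{W_i}$ decrease, so we have a sequence $\one\to L_1\to L_2\to\cdots$. Taking colimits gives a triangle
\begin{align*}
E&\longrightarrow\one\longrightarrow L,& E&\coloneqq\colim_iE_i,& L&\coloneqq\colim_iL_i.
\end{align*}
By (K1), $L$ lies in every $\cN_{W_i}$. Thus $L\in\cN_U=\cN_\Omega$.
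It is enough to prove that $c*c*E=0$. Indeed, the composite $E\to\one\to K*K$ is then zero by naturality, and $c*c$ factors through $L$.

We first check that $c*E_i=0$. Its composite with $K*E_i\to K$ equals $E_i\to\one\to K$, which is zero by Lemma~\ref{lem:spread}.
So $c*E_i$ lifts to a morphism $E_i\to K*L_i[-1]$.
Since $\psi_1$ fixes $W_i$, the kernel $K*L_i$ lies in $\cN_{W_i}$, and the lift is zero.

Put $S\coloneqq\bigoplus_iE_i$, so that $c*S=0$. The sequential colimit $E$ lies in a triangle
\[
S\longrightarrow S\longrightarrow E\xrightarrow{\ \partial\ }S[1].
\]
By naturality, $c*E$ vanishes on $S$. Hence $c*E=v\circ\partial$ for some $v:S[1]\to K*E$. Using naturality once more, we obtain
\[
c*c*E=(c*K*E)\circ v\circ\partial=(K*v)\circ(c*S[1])\circ\partial=0.\qedhere
\]
\end{proof}

\section{Cubes of kernels and the nerve theorem}\label{sec:nerve}
The purpose of this section is to extract topological information from the vanishing of a convolution of morphisms.
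Suppose that we are given triangles of kernels
\[
D_i\longrightarrow\one\xrightarrow{\ c_i\ }K_i,\qquad 1\le i\le N,
\]
and an open cover $\{B_1,\dots,B_N\}$ of $Z$ with nerve $\cR$.

\begin{notation}
For a non-empty subset $J=\{j_1<\dots<j_\ell\}$ of $\{1,\dots,N\}$, we put
\begin{align*}
D_J&\coloneqq D_{j_1}*\dots*D_{j_\ell},& B_J&\coloneqq B_{j_1}\cap\dots\cap B_{j_\ell}.
\end{align*}
\end{notation}

\begin{theorem}[Nerve theorem]\label{thm:nerve}
Assume the following:
\begin{enumerate}
\item $c_1*\dots*c_N=0$;
\item for each non-empty $J$ with $D_J\ne0$, the set $B_J$ is non-empty and contains $\Sigma(D_J)$.
\end{enumerate}
Then the canonical map $H^m(\cR)\to H^m(Z)$ is zero.
\end{theorem}
\begin{proof}
All colimits in this proof run over the non-empty sets $J$, with an arrow $J\to J'$ whenever $J\supset J'$.

The convolution of the $N$ arrows $D_i\to\one$ is a cubical diagram with vertices $D_J$ and terminal vertex $\one$.
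Convolution is exact in each variable, so the total cofiber of this cube is $K_1*\dots*K_N$. In other words, there is a triangle
\[
F\coloneqq\colim_JD_J\xrightarrow{\ \varepsilon\ }\one\xrightarrow{\ c_1*\dots*c_N\ }K_1*\dots*K_N.
\]
By (1), there is a morphism $s:\one\to F$ with $\varepsilon\circ s=\id$.

Let $V_J\coloneqq\RR$ if $B_J\ne\varnothing$ and $V_J\coloneqq0$ otherwise. Let $\RR_{B_J}$ be the constant sheaf on $B_J$ extended by zero. We have morphisms of diagrams
\begin{equation}\label{eq:diagrams}
\RR_{B_J}\longrightarrow V_J\otimes\RR_Z\longrightarrow\RR_Z.
\end{equation}
The colimit of the $\RR_{B_J}$ is the \v Cech resolution of $\RR_Z$, and the colimit $C$ of the $V_J$ is the simplicial chain complex of $\cR$.
So the first arrow of \eqref{eq:diagrams} gives a morphism
\[
\theta:\RR_Z\longrightarrow C\otimes\RR_Z.
\]
Up to sign, the canonical map sends $\nu\in H^m(\cR)=\Hom(C,\RR[m])$ to
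\[
(\nu\otimes\id)\circ\theta\in\Hom(\RR_Z,\RR_Z[m])=H^m(Z).
\]

We claim that $\theta$ comes from a morphism of kernels.
By (2), the map $V_J\otimes D_J\to D_J$ is an isomorphism for every $J$. This defines
\[
\zeta:F\simeq\colim_J(V_J\otimes D_J)\longrightarrow\colim_J(V_J\otimes\one)=C\otimes\one.
\]
Tensoring \eqref{eq:diagrams} with $\mu(D_J)\to\mu(\one)=\RR_Z$ gives a commutative diagram, natural in $J$:
\[
\begin{tikzcd}
\RR_{B_J}\otimes\mu(D_J)\ar[r]\ar[d]&V_J\otimes\mu(D_J)\ar[r]\ar[d]&\mu(D_J)\ar[d]\\
\RR_{B_J}\ar[r]&V_J\otimes\RR_Z\ar[r]&\RR_Z.
\end{tikzcd}
\]
By (2) and (K3), the support of $\mu(D_J)$ lies in $B_J$, so the two upper arrows are isomorphisms.
Now take colimits, which are finite and so commute with $\mu$.
The two outer columns become $\mu(\varepsilon)$, and the middle column becomes $\mu(\zeta)$.
The left square gives $\mu(\zeta)=\theta\circ\mu(\varepsilon)$, and hence $\theta=\mu(\zeta\circ s)$, as claimed.

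The image of $\nu$ in $H^m(Z)$ is therefore obtained, up to sign, by applying $\mu$ to
\[
(\nu\otimes\id)\circ\zeta\circ s:\one\longrightarrow\one[m].
\]
This morphism is zero by \eqref{eq:no top class}.
\end{proof}

\section{Large coverings and the non-existence theorem}\label{sec:large}
We now prove the general obstruction to positive loops. It involves one metric condition and one contact condition on a covering $\hat Y$.

\begin{definition}[Large coverings]\label{def:large}
We call $\hat Y$ \emph{large} if for every $r>0$ there are a compact set $Q\subset\hat Y$ and an alternating function $\nu:\hat Y^{m+1}\to\RR$ with the following properties:
\begin{enumerate}
\item the Alexander--Spanier coboundary of $\nu$ vanishes on tuples of diameter at most $r$;
\item $\nu$ vanishes on every tuple of diameter at most $r$ which is not contained in $Q$;
\item the Alexander--Spanier class of $\nu$ in $H^m_c(\hat Y)\simeq\RR$ is non-zero.
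\end{enumerate}
\end{definition}

\begin{definition}[Almost shrinkable exhaustions]
We say that $\hat Y$ has an \emph{almost shrinkable exhaustion} if each compact subset lies in a relatively compact open set which is almost shrinkable and admits a contact embedding into $\RR^m$.
\end{definition}

\begin{theorem}[Non-existence theorem]\label{thm:main}
Let $Y$ be a closed connected contact manifold, and let $\hat Y\to Y$ be a large covering with an almost shrinkable exhaustion. Then no positive loop of contactomorphisms of $Y$ lifts to a loop on $\hat Y$.
\end{theorem}

\subsection{Strategy of the proof}
Suppose that a positive loop lifts to a loop $\phi$ on $\hat Y$. Its Hamiltonian $h_t>0$ is pulled back from $Y$.
We cut $\phi$ off outside an almost shrinkable set $\Omega$ and write the result as a product of non-negative isotopies with small supports.
Theorem~\ref{thm:vanishing} then provides hypothesis (1) of Theorem~\ref{thm:nerve}, and the supports provide hypothesis (2).
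The sizes of the pieces are bounded independently of $\Omega$. We can therefore choose first the scale $r$, then the cocycle $\nu$, and only then the set $\Omega$.

\subsection{Fragmentation of the loop}
\begin{lemma}\label{lem:fragment}
There are constants $d>0$ and $\kappa\in\mathbb N$ with the following property. For every relatively compact open set $\Omega\subset\hat Y$, there are compactly supported non-negative isotopies $a^1,\dots,a^k$ of $\hat Y$ such that
\begin{enumerate}
\item the product $\psi\coloneqq a^1\cdots a^k$ satisfies $h_t^\psi>0$ on $\Omega$ for all $t$, and $\psi_1=\id$ on $\Omega$;
\item the supports of the $a^i$ cover $\Omega$ and have diameter at most $d$;
\item the set $\{1,\dots,k\}$ splits into at most $\kappa$ intervals, and distinct indices in the same interval give disjoint supports.
\end{enumerate}
\end{lemma}
\begin{proof}
Lift a finite partition of unity on $Y$, subordinate to evenly covered balls of diameter less than $1$, to a partition of unity $\{\chi_i\}$ on $\hat Y$.
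The sums $\chi$ of arbitrary subfamilies of $\{\chi_i\}$ are uniformly bounded in $C^1$.
So there is a constant $\Lambda$ such that every trajectory of every Hamiltonian $\chi h_t$ has length at most $\Lambda$ for $t\in[0,1]$.

The number of sets $\supp\chi_j$ within distance $2\Lambda$ of a given $\supp\chi_i$ is uniformly bounded.
Hence the $\chi_i$ can be colored with a finite number $\kappa$ of colors so that distinct functions of the same color have supports more than $2\Lambda$ apart. Put $d\coloneqq2\Lambda+1$.

Given $\Omega$, let $\chi_1,\dots,\chi_k$ be the functions whose supports meet $\overline\Omega^{+\Lambda}$, listed color by color.
Let $\psi^i$ be generated by $(\chi_1+\dots+\chi_i)h_t$, and put
\begin{align*}
a^i&\coloneqq(\psi^{i-1})^{-1}\psi^i,&\psi^0&\coloneqq\id.
\end{align*}
By \eqref{eq:hamiltonians}, $a^i$ is non-negative and is supported in $(\supp\chi_i)^{+\Lambda}$. This gives (3) and the diameter bound.

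The product $\psi$ equals $\psi^k$, whose Hamiltonian agrees with $h_t$ near $\overline\Omega^{+\Lambda}$.
So $\psi_t=\phi_t$ on $\Omega$ for all $t$, and (1) follows.
Finally, $h^\psi$ vanishes outside the union of the supports of the $a^i$, so this union contains $\Omega$.
\end{proof}

\subsection{Proof of the non-existence theorem}
\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
With $d$ and $\kappa$ as in Lemma~\ref{lem:fragment}, put
\begin{align*}
\rho&\coloneqq2\kappa d+1,& r&\coloneqq3(d+2\rho).
\end{align*}
Let $\nu$ and $Q$ be given by Definition~\ref{def:large} for this $r$.
Choose a relatively compact almost shrinkable open set $\Omega\supset Q^{+(2r+\rho)}$, and let $a^1,\dots,a^k$ and $\psi$ be given by Lemma~\ref{lem:fragment}.

A neighborhood of the compact set $\bigcup_i(\supp a^i)^{+\rho}$ embeds into $\RR^m$ with bounded image.
After a dilation, and a reflection $(x,y,z)\mapsto(x,-y,-z)$ if needed, it embeds into the Darboux ball of Assumption~\ref{ass:ball} preserving the coorientation.
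We regard this neighborhood as a subset of both $\hat Y$ and $Z$, and we extend our isotopies to $Z$ by the identity. Distances are always measured in $\hat Y$.

\medskip
\noindent\emph{Step 1: the triangles.}
Let $N\coloneqq2k+1$ and $a^{k+i}\coloneqq a^i$ for $1\le i\le k$.
For $i<N$, we take $D_i\to\one\to K_i$ to be the triangle of $a^i$, and we put $S_i\coloneqq\supp a^i$.
By Proposition~\ref{prop:continuation}(1),
\[
c_1*\dots*c_{2k}=c_\psi*c_\psi:\one\longrightarrow P\coloneqq K_\psi*K_\psi.
\]
By Theorem~\ref{thm:vanishing}, this morphism factors as $\one\to L\to P$ with $L\in\cN_\Omega$.
Convolving $L\to P$ on the left with $P^{-1}$, we define the last triangle
\[
D_N\coloneqq P^{-1}*L\longrightarrow\one\xrightarrow{\ c_N\ }K_N.
\]
Since $\psi_1$ fixes $\Omega$, we have $\Sigma(D_N)\subset S_N\coloneqq Z\setminus\Omega$.
The morphism $P*c_N$ vanishes on $L$, and so
\[
c_1*\dots*c_N=(P*c_N)\circ(c_\psi*c_\psi)=0.
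\]

\medskip
\noindent\emph{Step 2: the cover.}
Define open subsets of $Z$ by
\begin{align*}
B_i&\coloneqq\{y\in\hat Y\mid\dist(y,S_i)<\rho\}\quad(i<N),\\
B_N&\coloneqq Z\setminus\{y\in\Omega\mid\dist(y,\hat Y\setminus\Omega)\ge\rho\}.
\end{align*}
They cover $Z$. The sets $B_i$ with $i<N$ have diameter at most $r/3$, and $B_N$ is disjoint from $Q^{+2r}$.

Let $J=\{j_1<\dots<j_\ell\}$ satisfy $D_J\neq0$.
By Proposition~\ref{prop:continuation}(4), each partial convolution $D_{j_p}*\dots*D_{j_\ell}$ has its output set in $S_{j_p}$, and
\[
S_{j_p}\cap S_{j_{p+1}}\ne\varnothing\qquad(1\le p<\ell).
\]
By Lemma~\ref{lem:fragment}(3), the set $\{1,\dots,2k\}$ splits into at most $2\kappa$ intervals with disjoint supports in each. It follows that $J$ contains at most one index from each interval.

Suppose that $j_1<N$. Then $S_{j_1}$ is non-empty because $D_{j_1}\neq0$.
Each of its points is within distance $2\kappa d<\rho$ of $S_j$ for every $j\in J\setminus\{N\}$, and within the same distance of $\hat Y\setminus\Omega$ if $N\in J$. Hence
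\[
\Sigma(D_J)\subset S_{j_1}\subset B_J,\qquad S_{j_1}\neq\varnothing.
\]
These relations clearly hold for $J=\{N\}$ as well.
Theorem~\ref{thm:nerve} now shows that $H^m(\cR)\to H^m(Z)$ is zero, where $\cR$ is the nerve of $\{B_i\}$.

\medskip
\noindent\emph{Step 3: a class on the nerve.}
Pick a point $y_i\in B_i$ for each $i<N$ with $B_i\ne\varnothing$. Define a simplicial cochain on $\cR$ by
\[
\nu'(j_0,\dots,j_m)\coloneqq
\begin{cases}
\nu(y_{j_0},\dots,y_{j_m})&\text{if no index equals }N;\\
0&\text{otherwise}.
\end{cases}
\]
The points $y_j$ of a simplex form a tuple of diameter at most $2r/3$. So the cocycle condition holds on every $(m+1)$-simplex without the vertex $N$.
If an $(m+1)$-simplex has the vertex $N$, the points $y_j$ of the opposite face lie within $r/3$ of $B_N$, hence outside $Q$. Then $\nu'$ vanishes on all of its faces.
Thus $\nu'$ is a cocycle.

Take a triangulation of $Z$ so fine that the star of each vertex $v$ lies in some $B_{j(v)}$, and that the simplices meeting $Q^{+r}$ have diameter less than $r/3$.
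The assignment $v\mapsto j(v)$ is a simplicial map to $\cR$, and it induces the canonical map on cohomology.
The pull-back of $\nu'$ is given by $\nu(y_{j(v_0)},\dots,y_{j(v_m)})$ on the simplices meeting $Q^{+r}$, and is zero on the others.

Now apply the prism operator between the vertex maps $v\mapsto v$ and $v\mapsto y_{j(v)}$.
It involves only tuples of diameter at most $r$, and by Definition~\ref{def:large}(2) it contributes only on simplices meeting $Q$.
So the pull-back of $\nu'$ is cohomologous to the cocycle $(v_0,\dots,v_m)\mapsto\nu(v_0,\dots,v_m)$, extended by zero.
By Definition~\ref{def:large}(3), this cocycle is non-zero on the fundamental class of $Z$.
This contradicts Step~2.
\end{proof}

\section{Applications}\label{sec:applications}
We apply Theorem~\ref{thm:main} to the universal cover $\tilde Y$.
The orbits of a loop $\phi$ of diffeomorphisms of $Y$ represent a central element of $\pi_1(Y)$.
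If $\phi$ is positive and this element has finite order $k$, then $\phi^k$ is a positive loop which lifts to a loop on $\tilde Y$.
So whenever $\tilde Y$ is large and has an almost shrinkable exhaustion, the orbits of every positive loop have infinite order.

\subsection{Manifolds with an aspherical summand}
The aspherical case of the next lemma is classical; compare \cite{Gromov1983,Roe1993}.

\begin{lemma}\label{lem:large}
Let $Y=Y_0\#Y'$ be a closed oriented $m$-manifold, where $Y_0$ is aspherical and $Y'$ may be a sphere. Then $\tilde Y$ is large.
\end{lemma}
\begin{proof}
Let $X$ be the universal cover of $Y_0$. It is contractible and has a cocompact isometry group, so every ball is null-homotopic in a concentric ball whose radius depends only on its own.
By induction on $j$, we can therefore assign to each tuple $(x_0,\dots,x_j)$ of points of $X$ a smooth singular $j$-chain $\sigma(x_0,\dots,x_j)$ with three properties.
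The assignment is a chain map, it gives the geodesic simplex on small tuples, and the chain lies within a distance of $x_0$ that is bounded in terms of the diameter of the tuple.

Let $\omega$ be an $m$-form of integral $1$ supported in a small ball of $X$, and let $\nu_0$ be the antisymmetrization of
\[
(x_0,\dots,x_m)\longmapsto\int_{\sigma(x_0,\dots,x_m)}\omega.
\]
By Stokes' theorem, $\nu_0$ is a cocycle on all tuples. It satisfies Definition~\ref{def:large}(2) for every $r$, and its Alexander--Spanier class is $[\omega]$.

Let $Y_0^\circ\subset Y$ be the complement of an open ball in $Y_0$, and let $E$ be a component of its preimage in $\tilde Y$.
Choose a smooth map $Y_0^\circ\to Y_0$ which collapses the boundary to a point and maps the interior diffeomorphically onto the complement of that point. It lifts to a proper map $E\to X$.
Each boundary sphere of $E$ separates $\tilde Y$. So this map extends to a Lipschitz map $f:\tilde Y\to X$ which is constant on each component of $\tilde Y\setminus E$.
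We choose $\supp\omega$ away from the images of these spheres, and put $\nu\coloneqq f^*\nu_0$.

Property (1) is clear. Property (3) holds because $f$ is a diffeomorphism over a neighborhood of $\supp\omega$.
For (2), fix $r$ and consider a tuple of diameter at most $r$ on which $\nu\ne0$. Its image lies in a compact set $Q_0\subset X$ which depends only on $r$.
Since $\nu_0$ is alternating, the tuple is not contained in a single component of $\tilde Y\setminus E$.
Hence either one of its points lies in $E$, or a shortest path between two of its points crosses the boundary sphere of the component containing the first.
In both cases the tuple lies within distance $2r$ of the compact set $E\cap f^{-1}(Q_0)$.
\end{proof}

\begin{theorem}\label{thm:euclidean}
If the universal cover of a closed connected contact manifold $Y$ is the standard contact $\RR^m$, then the orbits of every positive loop have infinite order in $\pi_1(Y)$. In particular, there is no positive loop if $\pi_1(Y)$ has trivial center.
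\end{theorem}
\begin{proof}
The manifold $Y$ is aspherical, so $\tilde Y$ is large by Lemma~\ref{lem:large}. The round balls of Example~\ref{ex:balls} form an almost shrinkable exhaustion.
\end{proof}

\subsection{Universally tight three-manifolds}
We use two theorems of Eliashberg: a tight contact structure on $S^3$ is standard \cite{Eliashberg1992}, and so is a tight contact structure on $\RR^3$ \cite{Eliashberg1993}.
We also use the consequence of geometrization that the universal cover of a closed orientable irreducible three-manifold is diffeomorphic to $S^3$ or $\RR^3$; see \cite{AFW2015}.

\begin{lemma}\label{lem:exhaustion}
Let $Y$ be a closed connected universally tight contact three-manifold with infinite fundamental group. Then $\tilde Y$ has an almost shrinkable exhaustion.
\end{lemma}
\begin{proof}
Choose disjoint spheres which cut $Y$ into punctured irreducible manifolds.
Their lifts cut $\tilde Y$ into pieces arranged along a tree. Each piece is $S^3$ or $\RR^3$ with a locally finite family of disjoint balls removed.
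A given compact set lies in the pieces of a finite subtree.
In each copy of $\RR^3$ among them, we take a sufficiently big ball and isotope its boundary off the removed balls.
This shows that the compact set lies in the interior of a submanifold $A\subset\tilde Y$ diffeomorphic to $S^3$ minus finitely many open balls. The boundary of $A$ is non-empty because $\tilde Y$ is not compact.

Since $\tilde Y$ is tight, a small isotopy makes each boundary sphere convex with connected dividing set, and then gives it the characteristic foliation of a round sphere in $\RR^3$ \cite{Giroux1991}.
Capping off with round Darboux balls, we obtain a contact structure on $S^3$.
An overtwisted disk in it could be moved off the centers of these balls and then pushed into $A$ by contact dilations.
So this structure is tight, and hence standard.
The complement of a point in the standard $S^3$ is the standard $\RR^3$, so $\Omega\coloneqq\operatorname{int}A$ embeds into $\RR^3$.

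Join one boundary sphere of $A$ to each of the others by disjoint properly embedded arcs. By a $C^0$-small change we can make these arcs transverse to the contact structure \cite[Section~3.3]{Geiges2008}.
Their interiors form a contact submanifold $T$ of codimension two which is closed in $\Omega$.
The union of the caps and the arcs has a ball as a regular neighborhood in $S^3$, so its complement $\Omega\setminus T$ is diffeomorphic to $\RR^3$.
This complement is tight, hence standard, and it is shrinkable by Example~\ref{ex:balls}.
\end{proof}

\begin{theorem}\label{thm:three}
Let $Y$ be a closed connected universally tight contact three-manifold whose fundamental group is not virtually free. If $Y$ admits a positive loop of contactomorphisms, then its orbits have infinite order in $\pi_1(Y)$, and $Y$ is Seifert fibered.
\end{theorem}
\begin{proof}
A free product of finitely many finite or infinite cyclic groups is virtually free, so $Y$ has an aspherical prime summand.
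Lemmas~\ref{lem:large} and \ref{lem:exhaustion} allow us to apply Theorem~\ref{thm:main} to $\tilde Y$.
The orbits therefore represent a central element of infinite order.

A non-trivial free product has trivial center, so $Y$ is prime and aspherical.
A closed orientable irreducible three-manifold whose fundamental group has an infinite cyclic normal subgroup is Seifert fibered \cite{CJ1994,Gabai1992}.
\end{proof}

\subsection{Orders, norms and connected sums}
For a contact form $\alpha$, let $|\cdot|_\alpha$ be Shelukhin's norm on $\Cont_0(Y)$ \cite{Shelukhin2017}. It is the infimum of $\int_0^1\max|h_t|\,dt$ over all Hamiltonians generating a given element.

\begin{corollary}
Let $Y$ be a closed connected universally tight contact three-manifold which has an aspherical prime summand and is not Seifert fibered.
Then non-negative isotopies define a bi-invariant partial order on the group $\Cont_0(Y)$ itself.
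For every contact form $\alpha$, the time-$t$ map of the Reeb flow has norm $|t|$. In particular, $|\cdot|_\alpha$ is unbounded on $\Cont_0(Y)$.
\end{corollary}
\begin{proof}
There is no positive loop by Theorem~\ref{thm:three}. This implies the first assertion by \cite[Section~2.1]{EP2000}, and the second by \cite[Corollary~2.6]{Hedicke2024}.
\end{proof}

\begin{example}[Connected sums]
Let $Y_0$ be a prequantization bundle over the torus, and let $Y'$ be the standard $\RR P^3$ or the standard $S^1\times S^2$.
The manifolds $Y_0$ and $\RR P^3$ have periodic Reeb flows, and $S^1\times S^2$ even has a contractible positive loop \cite{HS2024}.
All three are universally tight, and so is $Y_0\#Y'$, because connected sums preserve tightness \cite{Colin1997}.
By Theorem~\ref{thm:three}, $Y_0\#Y'$ has no positive loop.
Thus the existence of positive loops is preserved neither by connected sums nor by subcritical contact surgery.
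\end{example}

\appendix
\section{Families of kernels and proof of Proposition~\ref{prop:continuation}}\label{app:families}
We reparametrize all isotopies by one fixed smooth non-decreasing function $\RR\to[0,1]$, so that they are stationary for $t\le0$ and for $t\ge1$.
For an isotopy $a$ of $Z$, we use the same letters $a_t$ and $h_t$ for the homogeneous lifts to $T^*M$ minus the zero section.

By \cite[Proposition~3.2 and Theorem~3.7]{GKS2012}, there is a unique sheaf $\KK_a$ on $M\times M\times\RR$ which restricts to $\one$ at $t=0$ and whose microsupport, away from the zero section, is
\begin{equation}\label{eq:GKS}
\big\{\big(a_t(p),-p,t,\tau\big)\ \big|\ p\neq0,\ \tau=-h_t(a_t(p))\big\}.
\end{equation}
It is constant in $t$ for $t\le0$ and for $t\ge1$, and $K_a$ is its restriction to $t=1$.
By uniqueness, $\KK_{ab}$ is the convolution of $\KK_a$ and $\KK_b$ relative to $\RR$.
The same statements hold for families with a second real parameter \cite[Remark~3.9]{GKS2012}.

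Suppose that $a$ is non-negative, so that $\MS(\KK_a)\subset\{\tau\le0\}$. Let $q$ be the projection to $M\times M$.
By the microlocal Morse lemma \cite[Proposition~5.4.17]{KS1990}, restriction to $t<0$ gives an isomorphism $q_*\KK_a\simeq\one$.
By adjunction, there is a morphism
\[
\gamma_a:q^{-1}\one\longrightarrow\KK_a,
\]
unique up to homotopy, which is the identity for $t<0$. Its restriction to $t=1$ is $c_a$.

\begin{proof}[Proof of Proposition~{\rm\ref{prop:continuation}}]
\noindent(1)~The relative convolution of $\gamma_a$ and $\gamma_b$ is the identity for $t<0$, so it equals $\gamma_{ab}$.

\smallskip
\noindent(2)~For each $s$, the path $t\mapsto g_sa_tg_s^{-1}$ is non-negative and runs from $\id$ to $a_1$.
The kernel of this two-parameter family has $\tau\le0$ on its microsupport, so the construction of $\gamma$ applies to it with the parameter $s$.
Since the endpoint does not depend on $s$, the restriction of this kernel to $t=1$ has no $ds$-component in its microsupport.
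It is therefore pulled back from $M\times M$ \cite[Proposition~5.4.5]{KS1990}.
Pull-back along a projection with fiber $\RR$ is fully faithful, so the restriction of $\gamma$ to $t=1$ is independent of $s$.
At $s=0$ it is $c_a$. At $s=1$ it is $K_g*c_a*K_g^{-1}$, by the uniqueness of $\KK$ and of $\gamma$.

\smallskip
\noindent(3)~Let $F$ be a kernel whose microsupport contains no pair $(0,q)$ with $q\ne0$. Since $M$ is compact, the estimates for tensor products and proper direct images \cite[Propositions~5.4.4 and 5.4.14]{KS1990} give
\begin{equation}\label{eq:composition}
\MS(F*G)\subset\{(p,q')\mid(p,-q)\in\MS(F)\text{ and }(q,q')\in\MS(G)\text{ for some }q\}.
\end{equation}
With $F=K_g$ we get $\Sigma(K_g*G)\subset g_1(\Sigma(G))$. The same inclusion for $g^{-1}$ gives equality.

\smallskip
\noindent(4)~Let $\mathbb D$ be the fiber of $\gamma_a$. It vanishes for $t<0$, and its microsupport lies in the union of those of $q^{-1}\one$ and $\KK_a$.
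Consider the open set $O$ of covectors $(p,q,t,\tau)$ with $p\ne0$ and $[p]\notin\supp a$.
By \eqref{eq:GKS}, $\tau$ vanishes on $\MS(\mathbb D)\cap O$, so this set is invariant under translation in $t$ by (K2).
It is empty for $t<0$, and hence empty.

The slice $t=1$ is non-characteristic for $\mathbb D$, so we obtain $\Sigma(D_a)\subset\supp a$.
The estimate \eqref{eq:composition} applies to $F=D_a$ and gives $\Sigma(D_a*G)\subset\supp a$.

Next let $M'\coloneqq M\setminus\pi(\supp a)$, which is non-empty by Assumption~\ref{ass:ball}.
Over $M'\times M\times\RR$, the microsupport of $\mathbb D$ lies in the zero section. So $\mathbb D$ is locally constant there, and thus zero.
It follows that $D_a*G$ vanishes on $M'\times M$ for every $G$.

Finally, suppose that $\Sigma(G)$ misses $\supp a$.
The triangle $D_a*G\to G\to K_a*G$ and part (3) show that $\Sigma(D_a*G)$ also misses $\supp a$, so it is empty.
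By \cite[Proposition~5.4.5]{KS1990}, $D_a*G$ is locally constant along each $M\times\{x\}$.
It vanishes on $M'\times\{x\}$ and $M$ is connected, so $D_a*G=0$.
\end{proof}

\end{document}
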